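\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\gr}{gr}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title[Jumping numbers and quasi-monomial valuations]{Jumping numbers and quasi-monomial valuations of graded families of ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

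\begin{abstract}
We prove the strong form of a conjecture of Jonsson and Musta\c t\u a: on an excellent regular scheme of equicharacteristic zero, or on a klt pair, every valuation which computes a finite jumping number of a graded family of ideals is quasi-monomial. A parallel argument shows that a Frobenius split valuation ring of a function field over an $F$-finite field is Abhyankar.
\end{abstract}

\maketitle

\section{Introduction}
General references for real valuations, multiplier ideals and asymptotic invariants of graded families are \cite{La}, \cite{JM1} and \cite{BFFU}. The valuation ideals of Abhyankar valuations are studied in \cite{ELS}, and the growth of value semigroups in \cite{CDK}. Filtrations defined by finitely many divisorial valuations are the subject of \cite{C1}, \cite{C2} and \cite{C3}.

Let $X$ be an integral, separated, regular, excellent scheme over $\QQ$. By a valuation on $X$ we mean a nontrivial real valuation $\nu$ of the function field which has a center on $X$. We write $\kappa(\nu)$ for its residue field and $\rr(\nu)$ for the rational rank of its value group. If $R$ is the local ring of the center, with residue field $\kappa(R)$, then Abhyankar's inequality \cite{Ab} is
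\begin{equation}\label{eqAb}
\rr(\nu)+\trdeg_{\kappa(R)}\kappa(\nu)\le \dim R.
\end{equation}
The valuation $\nu$ is quasi-monomial if there is a proper birational morphism $Y\to X$, with $Y$ regular, such that $\nu$ is monomial in a regular system of parameters at its center on $Y$. These are exactly the valuations for which (\ref{eqAb}) is an equality (\cite{ELS}, \cite[Section 3]{JM1}).

Every valuation has a log discrepancy $A(\nu)\in(0,\infty]$, whose properties we recall in Section \ref{SecFam}. We also allow $X$ to be a normal variety over a field of characteristic zero, with a $\QQ$-divisor $\Delta$ such that $(X,\Delta)$ is klt. In this case $A$ denotes the log discrepancy of the pair.

A graded family $\cI=\{I_n\}_{n\ge1}$ is a sequence of ideals on $X$, not all zero, with $I_mI_n\subset I_{m+n}$. Set $\nu(\cI)=\inf_n\nu(I_n)/n$. The jumping number of $\cI$ with respect to a nonzero ideal $\fq$ is
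\begin{equation}\label{eqJump}
\lct^{\fq}(\cI)=\inf_{\nu}\frac{A(\nu)+\nu(\fq)}{\nu(\cI)}.
\end{equation}
For $\fq=\cO_X$ this is the log canonical threshold of $\cI$. A valuation which attains the infimum is said to compute $\lct^{\fq}(\cI)$. When $\cI$ consists of the powers of an ideal, some divisor on a log resolution computes it. For an arbitrary family there is the following existence theorem.

\begin{Theorem}[{\cite[Theorem 7.3]{JM1}}]\label{TheoremJM}
If $X$ is regular, then $\lct^{\fq}(\cI)$ is computed by a valuation on $X$.
\end{Theorem}

The proof is by compactness and does not identify the valuation. Jonsson and Musta\c t\u a conjectured (\cite[Conjectures B and 7.4]{JM1}) that if $\lct^{\fq}(\cI)$ is finite, then some valuation computing it is quasi-monomial (the weak form), and that in fact every such valuation is (the strong form). They proved both forms in dimension at most two, building on \cite{FJ}. In \cite{JM2} they showed that the conjecture implies the openness conjecture for plurisubharmonic functions, whose strong version was later proved analytically in \cite{GZ}. The main result in higher dimensions is due to Xu.

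\begin{Theorem}[{\cite[Theorem 1.1]{Xu}}]\label{TheoremXu}
Let $(X,\Delta)$ be a klt pair over an algebraically closed field of characteristic zero. If the log canonical threshold of $\cI$ is finite, then it is computed by some quasi-monomial valuation.
\end{Theorem}

This is the weak form for $\fq=\cO_X$. To our knowledge, the strong form has remained open in every dimension at least three, even for $\fq=\cO_X$ on affine space, and so has the weak form for general $\fq$. We prove the whole conjecture.

\begin{Theorem}\label{Theorem1}
Let $X$ be regular or klt as above. Suppose that $\cI$ is a graded family and $\fq$ is a nonzero ideal with $\lct^{\fq}(\cI)<\infty$. Then every valuation which computes $\lct^{\fq}(\cI)$ is quasi-monomial.
\end{Theorem}

With Theorem \ref{TheoremJM}, this gives the weak form on regular schemes for all $\fq$.

The proof uses only one property of the valuation. Let $R$ be the local ring of the center of $\nu$, and write $\omega\ge\nu$ on $R$ if $\omega(f)\ge\nu(f)$ for all $f\in R$. For $0\ne g\in R$, we say that $\nu$ is \emph{$g$-minimal} on $R$ if $A(\nu)<\infty$ and
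\begin{equation}\label{eqMin}
A(\omega)+\omega(g)\ge A(\nu)+\nu(g)\quad\mbox{for all valuations $\omega\ge\nu$ on $R$}.
\end{equation}
A condition of this kind appears in \cite[Theorem 7.8]{JM1}.

\begin{Theorem}\label{Theorem2}
Let $X$ be regular or klt as above. A valuation on $X$ which is $g$-minimal for some $g\ne0$ is quasi-monomial.
\end{Theorem}

Theorem \ref{Theorem2} applies to minimizers of (\ref{eqJump}) with $\nu(\cI)$ replaced by any finite nonnegative function which is increasing in $\nu$. Examples are the asymptotic value of a subadditive system of ideals, such as the multiplier ideals of a plurisubharmonic function, and the maximal and mean orders of vanishing $T(\nu)$ and $S(\nu)$ of a big line bundle $L$ in \cite{BJ}. Thus every valuation computing $\alpha(L)=\inf A/T$ or $\delta(L)=\inf A/S$ on a projective klt variety is quasi-monomial. For $\delta(L)$ with $L$ ample, this was known from \cite{BJ} and \cite{Xu}.

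On smooth varieties the converse is elementary, so we obtain a characterization.

\begin{Theorem}\label{Theorem3}
Let $R$ be a local ring of a smooth variety over a field of characteristic zero, and let $\nu$ be a valuation dominating $R$. The following conditions are equivalent.
\begin{enumerate}
\item[1)] $\nu$ is quasi-monomial.
\item[2)] $\nu$ computes a finite jumping number $\lct^{\fq}(\cI)$ on $\Spec(R)$.
\item[3)] $\nu$ is $g$-minimal on $R$ for some $g\neq 0$.
\end{enumerate}
\end{Theorem}

It is well known that ``quasi-monomial'' cannot be replaced by ``divisorial'' (see \cite[Section 8]{JM1}).

\begin{Example}
There is a graded family on $k[x,y]_{(x,y)}$ whose log canonical threshold is not computed by a divisorial valuation.
\end{Example}

\begin{proof}
Let $\nu$ be monomial with $\nu(x)=1$ and $\nu(y)=\sqrt2$, and let $I_n=\{f\mid\nu(f)\ge n\}$. Then $\nu(\cI)=1$. If $\omega(\cI)=1$, then $\omega\ge\nu$, so $A(\omega)\ge\omega(x)+\omega(y)\ge1+\sqrt2=A(\nu)$. Equality forces $\omega(x)=1$ and $\omega(y)=\sqrt2$.
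\end{proof}

The proof of Theorem \ref{TheoremXu} uses the boundedness of complements \cite{Bi}. Our proof instead has parallels with Cutkosky's extension of McAdam's theorem \cite{C1}. He shows that if a valuation centered at the maximal ideal is irredundant in a $\QQ$-divisorial filtration, then the analytic spread attains its upper bound $\dim R$. Irredundancy leaves room to split a small ample piece off the divisor of the filtration, and the vanishing of an $H^1$ then lifts enough sections from a prime divisor to force the maximal dimension.

For us the upper bound is (\ref{eqAb}), and there is no prime divisor to restrict to. We make an analogous splitting in the value semigroup. If the value of a fraction $a/b$ lies in the interior of the cone spanned by the semigroup, then a small multiple of $\nu(b)$ can be split off from it (Lemma \ref{LemmaSlack}). Together with the vanishing of an $H^1$, this shows that the initial form of $ga/b$ lifts to $R$ (Proposition \ref{PropLift}). So the value semigroup contains a translate of its saturation, and a count of lattice points forces equality in (\ref{eqAb}).

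In positive characteristic, a Frobenius splitting can do the lifting. Frobenius splitting of valuation rings was studied by Datta and Smith \cite{DS}, and Datta \cite{Da} proved that Abhyankar valuation rings of function fields over a perfect field are Frobenius split. We prove the converse, which as far as we know was available only in special cases. Here the valuation may have any rank.

\begin{Theorem}\label{Theorem4}
Let $K$ be a finitely generated extension of a field $k$ of characteristic $p>0$ with $[k:k^p]<\infty$, and let $\nu$ be a valuation of $K$ which is trivial on $k$. If the valuation ring of $\nu$ is Frobenius split, then $\rr(\nu)+\trdeg_k\kappa(\nu)=\trdeg_kK$.
\end{Theorem}

\section{Graded families on excellent regular local rings}\label{SecFam}
In Sections \ref{SecFam}, \ref{SecDiv} and \ref{SecMain}, $R$ is an excellent regular local ring containing $\QQ$, with maximal ideal $m_R$ and quotient field $K$, and $X=\Spec(R)$. Projective log resolutions exist by \cite{Te}.

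We need the following facts from \cite[Section 5]{JM1}. Let $\pi:Y\to X$ be proper and birational with $Y$ regular. The relative canonical divisor $K_{Y/X}$ is effective and exceptional, and
\begin{equation}\label{eqChange}
A_X(\nu)=A_Y(\nu)+\nu(K_{Y/X}).
\end{equation}
The log discrepancy is unchanged by localizing at the center of the valuation. If $\sum E_i$ is a simple normal crossings divisor on $Y$ containing the exceptional locus, and $K_{Y/X}=\sum k_iE_i$, then
\begin{equation}\label{eqA}
A(\nu)\ge\sum(1+k_i)\nu(E_i).
\end{equation}
Equality holds if $\nu$ is monomial in local equations of the $E_i$. If $\nu$ dominates $R$, then we have the Izumi inequality
\begin{equation}\label{eqIzumi}
\nu(f)\le A(\nu)\ord_{m_R}(f)\quad\mbox{for $f\in m_R$}.
\end{equation}

For a nonzero ideal $I$, let $\cJ(I^c)$ be its multiplier ideal. By \cite[Sections 2 and 6]{JM1}, for every graded family $\cI$,
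\begin{equation}\label{eqApprox}
0<\lambda<\lct^{\fq}(\cI)\quad\mbox{implies}\quad\fq\subset\cJ(I_n^{\lambda/n})\mbox{ for some $n$}.
\end{equation}

For a valuation $\nu$ dominating $R$ and $c\in\RR_{\ge0}$, let $I(\nu)_c=\{f\in R\mid\nu(f)\ge c\}$. This ideal contains a power of $m_R$. In particular, $\nu$ takes only finitely many values on $R$ below any given bound.

\begin{Lemma}\label{LemmaApprox}
Suppose that $\nu$ dominates $R$ and is $g$-minimal, and that $0<\lambda<A(\nu)+\nu(g)$. Then $g\in\cJ(I(\nu)_n^{\lambda/n})$ for some $n\in\ZZ_{>0}$.
\end{Lemma}

\begin{proof}
Let $\cI=\{I(\nu)_n\}$, and let $\omega$ be a valuation with $\omega(\cI)>0$, scaled so that $\omega(\cI)=1$. For $0\neq f\in R$ and $m>0$ we have $f^m\in I(\nu)_{\lfloor m\nu(f)\rfloor}$, so $m\omega(f)\ge\lfloor m\nu(f)\rfloor$. Letting $m\to\infty$ gives $\omega\ge\nu$ on $R$. By (\ref{eqMin}), $\lct^{(g)}(\cI)\ge A(\nu)+\nu(g)$. Now apply (\ref{eqApprox}).
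\end{proof}

\section{Divisors on a log resolution}\label{SecDiv}
Let $\pi:Y\to X$ be a projective birational morphism with $Y$ regular. Let $E=\sum E_i$ be a simple normal crossings divisor containing the exceptional locus. We write $(f)$ for the divisor of $f\in K^*$ on $Y$. For an effective $\QQ$-divisor $D$ supported on $E$, define
$$
\cF(D)=\cO_Y(K_{Y/X}-\lfloor D\rfloor),\qquad \cJ(D)=\Gamma(Y,\cF(D))\subset K.
$$
If $I\cO_Y=\cO_Y(-F)$ with $F$ supported on $E$, then $\cJ(cF)=\cJ(I^c)$.

We use the relative Kawamata--Viehweg vanishing theorem in the following form:
\begin{equation}\label{eqVan}
H^1(Y,\cF(D))=0\quad\mbox{if $-D$ is $\pi$-nef}.
\end{equation}
For varieties this is classical (\cite[Chapter 9]{La}). For excellent $\QQ$-schemes with a dualizing complex, which include $X$, it is due to Murayama \cite{Mur}.

\begin{Lemma}\label{LemmaBounds}
Let $D$ be an effective $\QQ$-divisor supported on $E$, and let $f\in\cJ(D)$.
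\begin{enumerate}
\item[1)] If $0\ne b\in R$ and $D\ge(b)$, then $f\in bR$.
\item[2)] $\nu(f)+A(\nu)\ge\nu(D)$ for every valuation $\nu$ on $X$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume that $f\neq0$. In 1), we have $(f/b)+K_{Y/X}\ge0$. Since $K_{Y/X}$ is exceptional and $R$ is normal, $f/b\in R$. For 2), write $D=\sum d_iE_i$. Then $(f)\ge\sum(d_i-1-k_i)E_i$, and we apply (\ref{eqA}).
\end{proof}

The next lemma is a variant of the summation formula for multiplier ideals of Musta\c t\u a \cite{Mus} and Takagi \cite{Ta}, and its proof is modeled on that of Jow and Miller \cite{JoM}. The minimum of two divisors is taken coefficient by coefficient.

\begin{Lemma}\label{LemmaSum}
Let $G$, $D_0$ and $D_1$ be effective $\QQ$-divisors supported on $E$ whose negatives are $\pi$-nef. Suppose that every point of $Y$ has a neighborhood on which $D_0\le D_1$ or $D_1\le D_0$. Let $t\in[0,1]$ be rational and let $D_t=(1-t)D_0+tD_1$. Then
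$$
\cJ(G+\min\{D_0,D_1\})=\cJ(G+\min\{D_0,D_t\})+\cJ(G+\min\{D_t,D_1\}).
$$
\end{Lemma}

\begin{proof}
Let $\cF'=\cF(G+\min\{D_0,D_t\})$ and $\cF''=\cF(G+\min\{D_t,D_1\})$. Consider the complex
$$
0\to\cF(G+D_t)\to\cF'\oplus\cF''\to\cF(G+\min\{D_0,D_1\})\to0,
$$
whose maps are $f\mapsto(f,-f)$ and addition. On an open set where $D_0\le D_1$, we have $D_0\le D_t\le D_1$. There $\cF''$ is the left hand term and $\cF'$ is the right hand term, so the complex is exact. On an open set where $D_1\le D_0$, the roles of $\cF'$ and $\cF''$ are exchanged. Thus the complex is exact on $Y$. By (\ref{eqVan}), $H^1(Y,\cF(G+D_t))=0$, and the lemma follows by taking global sections.
\end{proof}

\section{The saturation of a semigroup}\label{SecSemi}
Let $S$ be a submonoid of a torsion free abelian group $\Gamma$. Suppose that $\sigma_1,\ldots,\sigma_r\in S$ form a basis of $\Gamma\otimes\QQ$. Set $\sigma=\sigma_1+\cdots+\sigma_r$ and
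$$
\overline S=\{\gamma\in\Gamma\mid m\gamma\in S\mbox{ for some }m\in\ZZ_{>0}\}.
$$
An element of $\Gamma$ which is a nonnegative rational combination of elements of $S$ lies in $\overline S$. The arguments of this section are in the spirit of \cite{KK}. The first lemma plays the part of the decomposition into a small ample divisor and an effective divisor in \cite{C1}.

\begin{Lemma}\label{LemmaSlack}
If $\gamma\in\sigma+\overline S$ and $\beta\in S$, then $m\gamma-\beta\in S$ for some $m\in\ZZ_{>0}$.
\end{Lemma}

\begin{proof}
Write $\gamma=\sigma+\tau$ with $\tau\in\overline S$, and $N\beta=\sum n_i\sigma_i$ with $N\in\ZZ_{>0}$ and $n_i\in\ZZ$. Choose $m>0$ such that $m\tau\in S$ and $m\ge n_i$ for all $i$. Then
$$
m\gamma-\beta=m\tau+\sum(m-n_i)\sigma_i+(N-1)\beta\in S.\qedhere
$$
\end{proof}

\begin{Lemma}\label{LemmaCount}
Let $\ell:\Gamma\to\RR$ be a homomorphism which is nonnegative on $S$. Suppose that $\{\gamma\in\overline S\mid\ell(\gamma)\le n\}$ is finite for every $n$. Then there is a constant $C$ such that
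$$
\#\{\gamma\in S\mid\ell(\gamma)\le n\}\le Cn^r\quad\mbox{for all $n\in\ZZ_{>0}$}.
$$
\end{Lemma}

\begin{proof}
Let $\Lambda=\bigoplus\ZZ\sigma_i$. Each coset of $\Lambda$ in $\Gamma$ contains an element $\sum q_i\sigma_i$ with rational $0\le q_i<1$. This element lies in $\overline S$ and has $\ell$-value at most $\ell(\sigma)$. Hence $[\Gamma:\Lambda]$ is finite.

Now let $\gamma=\sum q_i\sigma_i\in S$ satisfy $\ell(\gamma)\le n$. The element
$$
\tau=\sum\left\lceil\frac{q_i}{n}\right\rceil\sigma_i=\frac{\gamma}{n}+\sum\left(\left\lceil\frac{q_i}{n}\right\rceil-\frac{q_i}{n}\right)\sigma_i
$$
lies in $\overline S$, and $\ell(\tau)\le1+\ell(\sigma)$. So $\tau$ belongs to a finite set which is independent of $\gamma$ and $n$. Thus $|q_i|\le C'n$ for a constant $C'$. Each coset of $\Lambda$ contains at most $(2C'n+1)^r$ such elements $\gamma$.
\end{proof}

\section{Minimal valuations and their semigroups}\label{SecMain}
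Here we treat the case of an algebraic residue field extension. Throughout the section, $\nu$ is a valuation which dominates $R$ and is $g$-minimal, and $\kappa(\nu)$ is algebraic over $\kappa(R)$.

Let $\Gamma=\nu(K^*)$ and $S=\nu(R\setminus\{0\})$. The rank $r=\rr(\nu)$ is finite by (\ref{eqAb}). Since $S$ generates $\Gamma$, we may choose $\sigma_1,\ldots,\sigma_r\in S$ and define $\sigma$ and $\overline S$ as in Section \ref{SecSemi}.

\begin{Proposition}\label{PropLift}
Suppose that $\rho\in K^*$ and $\nu(\rho)\in\sigma+\overline S$. Then there exists $f\in R$ such that $\nu(g\rho-f)>\nu(g\rho)$.
\end{Proposition}

\begin{proof}
Write $\rho=a/b$ with $a,b\in R$. By Lemma \ref{LemmaSlack}, there are $m\in\ZZ_{>0}$ and $b'\in R$ with $m\nu(\rho)=\nu(b)+\nu(b')$. Let
$$
u=b^{m+1}b',\quad\mbox{so that}\quad\nu(u)=m\nu(a).
$$
The residue of $a^m/u$ is algebraic over $\kappa(R)$. Lifting its minimal polynomial, we find $c_1,\ldots,c_e\in R$ such that
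$$
h=a^{me}+c_1a^{m(e-1)}u+\cdots+c_eu^e
$$
satisfies $\nu(h)>me\,\nu(a)$. We may assume that $h\ne0$, after adding a nonzero element of $m_R$ to $c_e$ if necessary. Set
$$
\delta=\frac{\nu(h)}{me}-\nu(a)>0,\qquad t=\frac1{m+1}.
$$
For every valuation $\omega$ on $X$ we have
\begin{equation}\label{eqInt}
\omega(a)\ge\min\left\{\frac{\omega(u)}{m},\frac{\omega(h)}{me}\right\}.
\end{equation}
Indeed, if $m\omega(a)<\omega(u)$, then the first term of $h$ has smaller value than all the others, so $\omega(h)=me\,\omega(a)$.

Choose a positive rational number $\lambda$ with
\begin{equation}\label{eqLambda}
A(\nu)+\nu(g)-t\delta<\lambda<A(\nu)+\nu(g).
\end{equation}
By Lemma \ref{LemmaApprox}, $g\in\cJ(I(\nu)_n^{\lambda/n})$ for some $n$. Let $\pi:Y\to X$ be a projective log resolution of the ideals $I(\nu)_n$, $uhR$ and $(u^e,h)R$. Write $I(\nu)_n\cO_Y=\cO_Y(-F)$, and set
$$
G=\frac{\lambda}{n}F,\qquad D_0=\frac1m(u),\qquad D_1=\frac1{me}(h),\qquad D_t=(1-t)D_0+tD_1.
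$$
The divisor $-G$ is $\pi$-nef, and $D_0$ and $D_1$ are rational multiples of principal divisors. Since $(u^e,h)\cO_Y$ is invertible, near each point of $Y$ one of $u^e$ and $h$ divides the other. So the hypotheses of Lemma \ref{LemmaSum} hold.

By (\ref{eqInt}), $(a)\ge\min\{D_0,D_1\}$. As $g\in\cJ(G)$, it follows that $ga\in\cJ(G+\min\{D_0,D_1\})$. Hence
$$
ga=f_1+f_2,\qquad f_1\in\cJ(G+\min\{D_0,D_t\}),\quad f_2\in\cJ(G+\min\{D_t,D_1\}).
$$

Since $b^{m+1}$ divides $u$, we have $D_0\ge\frac{m+1}{m}(b)$ and $D_t\ge\frac{m}{m+1}D_0\ge(b)$. By 1) of Lemma \ref{LemmaBounds}, $f_1=bf$ for some $f\in R$.

Near the center of $\nu$ on $Y$, the divisor $\min\{D_t,D_1\}$ is either $D_t$ or $D_1$. These have values $\nu(a)+t\delta$ and $\nu(a)+\delta$. Also $\nu(G)\ge\lambda$. By 2) of Lemma \ref{LemmaBounds} and (\ref{eqLambda}),
$$
\nu(f_2)\ge\lambda+\nu(a)+t\delta-A(\nu)>\nu(ga).
$$
Thus $g\rho-f=f_2/b$ has value greater than $\nu(g\rho)$.
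\end{proof}

\begin{Proposition}\label{PropRank}
We have $\nu(g)+\sigma+\overline S\subset S$, the field $\kappa(\nu)$ is finite over $\kappa(R)$, and $\rr(\nu)=\dim R$.
\end{Proposition}

\begin{proof}
The inclusion is immediate from Proposition \ref{PropLift}. Since $S$ has finitely many elements below any bound, the same is then true of $\overline S$. By Lemma \ref{LemmaCount}, with $\ell$ the inclusion of $\Gamma$ in $\RR$, we have $\#(S\cap[0,n])\le Cn^r$ for all $n\in\ZZ_{>0}$.

Choose $\rho_0\in K$ with $\nu(\rho_0)=\sigma$. Consider the $R$-linear map $I(\nu)_{\nu(g)+\sigma}\to\kappa(\nu)$ which sends $f$ to the residue of $f/(g\rho_0)$. Applying Proposition \ref{PropLift} to the products of $\rho_0$ with units of the valuation ring, we see that this map is surjective. Its source is finitely generated, so $N=[\kappa(\nu):\kappa(R)]$ is finite.

For $\gamma\in S$, the quotient of $I(\nu)_\gamma$ by the elements of value greater than $\gamma$ embeds in $\kappa(\nu)$. Therefore
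$$
\operatorname{length}(R/I(\nu)_n)\le N\cdot\#(S\cap[0,n])\le NCn^r.
$$
On the other hand, $I(\nu)_n\subset m_R^{\lceil n/A(\nu)\rceil}$ by (\ref{eqIzumi}). So this length is at least a positive multiple of $n^{\dim R}$. Hence $r\ge\dim R$, and equality follows from (\ref{eqAb}).
\end{proof}

\section{Proof for excellent schemes and klt pairs}
We return to the schemes $X$ of the introduction.

\begin{proof}[Proof of Theorem \ref{Theorem2}]
Let $R$ be the local ring of the center of $\nu$, and suppose that $\nu$ is $g$-minimal on $R$. Choose units $z_1,\ldots,z_s$ of the valuation ring whose residues form a transcendence basis of $\kappa(\nu)$ over $\kappa(R)$. Let $\pi:Y\to X$ be a proper birational morphism, with $Y$ regular, such that each $z_i$ defines a morphism from $Y$ to $\PP^1$. Let $T$ be the local ring of the center of $\nu$ on $Y$. Then the $z_i$ are units of $T$, so $\kappa(\nu)$ is algebraic over $\kappa(T)$.

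There is a $\QQ$-divisor $B$ on $Y$ such that $A(\omega)=A_Y(\omega)+\omega(B)$ for all valuations $\omega$. In the regular case $B=K_{Y/X}$, by (\ref{eqChange}). For a pair, $B=K_Y-\pi^*(K_X+\Delta)$, by the definition of its log discrepancy (see \cite{BFFU}). In particular $A_Y(\nu)<\infty$.

Choose $0\ne g'\in T$ such that $B'=(g')-B$ is effective on $\Spec(T)$. If $\omega\ge\nu$ on $T$, then $\omega\ge\nu$ on $R$ and $\omega(B')\ge\nu(B')$. Thus
\begin{align*}
A_Y(\omega)+\omega(gg')&=A(\omega)+\omega(g)+\omega(B')\\
&\ge A(\nu)+\nu(g)+\nu(B')=A_Y(\nu)+\nu(gg').
\end{align*}
So $\nu$ is $gg'$-minimal on $T$. By Proposition \ref{PropRank}, $\rr(\nu)=\dim T$. Call this number $d$.

Take $x_1,\ldots,x_d\in T$ with rationally independent values. Let $Y'\to Y$ be a proper birational morphism, with $Y'$ regular, on which the divisors of the $x_i$ are supported on a simple normal crossings divisor. Let $T'$ be the local ring of the center of $\nu$ on $Y'$, and let $y_1,\ldots,y_e$ be local equations of the components through that center. Each $x_i$ is a unit times a monomial in the $y_j$, so the $\nu(y_j)$ span a $\QQ$-vector space of dimension $d$. Also $e\le\dim T'\le\dim T=d$, by the dimension inequality.

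Hence $y_1,\ldots,y_d$ is a regular system of parameters of $T'$ with rationally independent values. Modulo any power of $m_{T'}$, an element of $T'$ is a finite sum of units times distinct monomials in the $y_j$. These monomials have distinct values, so $\nu$ is monomial in $y_1,\ldots,y_d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem1}]
Suppose that $\nu$ computes $\lambda=\lct^{\fq}(\cI)<\infty$. Then $A(\nu)+\nu(\fq)=\lambda\nu(\cI)$, so $A(\nu)$ is finite. Let $R$ be the local ring of the center of $\nu$, and choose $g\in\fq R$ with $\nu(g)=\nu(\fq)$. If $\omega\ge\nu$ on $R$, then
$$
A(\omega)+\omega(g)\ge A(\omega)+\omega(\fq)\ge\lambda\omega(\cI)\ge\lambda\nu(\cI)=A(\nu)+\nu(g).
$$
Thus $\nu$ is $g$-minimal, and Theorem \ref{Theorem2} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem3}]
We have just shown that 2) implies 3) and that 3) implies 1). That 1) implies 2) is a standard computation with logarithmic forms. Let $k$ be the ground field and $n=\trdeg_kK$, where $K$ is the quotient field of $R$. Suppose that $\nu$ is monomial in regular parameters $y_1,\ldots,y_d$ of the local ring $T$ of its center on a regular model. Let $y_{d+1},\ldots,y_n$ be units of $T$ whose residues form a transcendence basis of $\kappa(T)$ over $k$. Then $dy_1\wedge\cdots\wedge dy_n$ generates $\Omega^n_{T/k}$.

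Write $y_i=a_i/b$ with $a_i,b\in R$, and let $h=ba_1\cdots a_n$. Let $\theta$ generate $\Omega^n_{R/k}$, and define $g$ by
$$
g\,\theta=h\,\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_n}{y_n}.
$$
Expanding $dy_i/y_i=da_i/a_i-db/b$ shows that $g\in R$. A wedge of logarithmic differentials has at most a simple pole along any prime divisor $E$ over $\Spec(R)$, and $\theta$ has order $A(\ord_E)-1$ along $E$. Thus $A(\ord_E)+\ord_E(g)\ge\ord_E(h)$ for all $E$, and so $\lct^{(g)}(\{h^mR\})\ge1$.

Write $\theta=j\,dy_1\wedge\cdots\wedge dy_n$ with $j\in T$. Then $A(\nu)=\nu(jy_1\cdots y_n)$ by the case of equality in (\ref{eqA}), and $gjy_1\cdots y_n=h$. Hence $A(\nu)+\nu(g)=\nu(h)>0$, so $\nu$ computes this jumping number.
\end{proof}

\section{Frobenius split valuation rings}
We now prove Theorem \ref{Theorem4}. Let $V$ be the valuation ring of $\nu$, with maximal ideal $m_V$ and value group $\Gamma$. After adjoining to $k$ lifts of a transcendence basis of $\kappa(\nu)$, we may assume that $\kappa(\nu)$ is algebraic over $k$. Let $r=\rr(\nu)$ and $d=\trdeg_kK$. By Abhyankar's inequality it suffices to show that $r\ge d$.

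A Frobenius splitting is an additive map $\phi:V\to V$ with $\phi(a^pb)=a\phi(b)$ and $\phi(1)=1$. It extends to $K$. We may assume that $\phi(m_V)\subset m_V$. Indeed, if $m_V$ is not principal, then each of its elements is divisible by the $p$-th power of an element of $m_V$, and the inclusion is automatic. If $m_V=zV$, let $j<p$ be maximal such that $\phi(z^ju)=1$ for some $u\in V$, and replace $\phi$ with $a\mapsto\phi(z^jua)$.

Let $\gr(K)$ be the associated graded ring of $\nu$. Each of its graded pieces is isomorphic to $\kappa(\nu)$. Write $\ini(\rho)$ for the initial form of $\rho\in K^*$. For a finite dimensional $k$-subspace $M\subset K$, let $\ini(M)$ be the span of its initial forms, which has the same dimension as $M$. For $q=p^e$,
\begin{equation}\label{eqRoot}
\ini(h)=\ini(\rho^q)\quad\mbox{implies}\quad\ini(\phi^e(h))=\ini(\rho),
\end{equation}
since $h=\rho^q(1+x)$ with $x\in m_V$, and then $\phi^e(h)=\rho(1+\phi^e(x))$.

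Let $W\subset K$ be a finite dimensional $k$-subspace which contains $1$, generates $K$ as a field over $k$, and contains elements whose values form a basis of $\Gamma\otimes\QQ$. The following contraction estimate is of the type introduced by Anderson \cite{An}.

\begin{Lemma}\label{LemmaContract}
For each $n\in\NN$ there is a finite dimensional $k$-subspace $M_n\subset K$ such that $\phi^e(W^{np^e})\subset M_n$ for all $e\geq1$.
\end{Lemma}

\begin{proof}
Let $w_1,\ldots,w_N$ be a basis of $W$. Let $\mathcal B$ be the finite set of products of an element of a fixed basis of $k$ over $k^p$ with a monomial in the $w_i$ whose exponents are less than $p$. Every element of $W^m$ has the form $\sum_{b\in\mathcal B}f_b^pb$ with $f_b\in W^{\lfloor m/p\rfloor}$. Choose $C$ and $0\ne g\in W^C$ with $g\phi(\mathcal B)\subset W^C$. Then $\phi(W^m)\subset g^{-1}W^{\lfloor m/p\rfloor+C}$, and so
$$
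\phi(g^{-2}W^m)=g^{-1}\phi(g^{p-2}W^m)\subset g^{-2}W^{\lfloor m/p\rfloor+2C}.
$$
Iterating this, starting from $W^{np^e}\subset g^{-2}W^{np^e+2C}$, shows that we can take $M_n=g^{-2}W^{n+5C}$.
\end{proof}

Consider the domains
$$
G=\bigoplus_{n\ge0}\ini(W^n)t^n\subset L=\gr(K)[t,t^{-1}],
$$
graded by $\ZZ\times\Gamma$. Let $S$ be the monoid of degrees of nonzero homogeneous elements of $G$. It contains a basis of $(\ZZ\times\Gamma)\otimes\QQ$, which has dimension $r+1$. Define $\sigma$ and $\overline S$ as in Section \ref{SecSemi}.

Every homogeneous element of $L$ is a quotient of homogeneous elements of $G$. If its degree lies in $\overline S$, then it is integral over $G$. This is because some power of it is a product of an element of $G$ and an element of $\kappa(\nu)$, which is algebraic over $k$.

Let $\xi=\ini(\rho)t^n$ have degree in $\sigma+\overline S$. Then $G[\xi]$ is generated as a $G$-module by finitely many powers of $\xi$, so $cG[\xi]\subset G$ for some nonzero homogeneous $c\in G$. By Lemma \ref{LemmaSlack}, the degree of $\xi^m/c$ lies in $S$ for some $m>0$, so $\xi^m/c$ is integral over $G$. Clearing denominators in an integral equation shows that a power of $\xi$ lies in $cG[\xi]$. Hence all large powers of $\xi$ lie in $G$.

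In particular, for large $q=p^e$ there is $h\in W^{nq}$ with $\ini(h)=\ini(\rho^q)$. By (\ref{eqRoot}) and Lemma \ref{LemmaContract}, $\ini(\rho)\in\ini(M_n)$.

Since $\ini(M_n)$ is finite dimensional, it follows that $[\kappa(\nu):k]$ is finite, and that $\sigma+\overline S$ has finitely many elements with a given first coordinate. Lemma \ref{LemmaCount}, with $\ell$ the first coordinate, now gives
$$
\sum_{m=0}^n\dim_kW^m\le[\kappa(\nu):k]\,Cn^{r+1}.
$$
As $W$ contains $1$ and a transcendence basis of $K$, we have $\dim_kW^m\ge\binom{m+d}{d}$. Thus $r\ge d$, which proves Theorem \ref{Theorem4}.

\end{document}
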